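\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\Large\bfseries Singular Minimizing Domains for the Fractional Bernoulli Problem: All Orders in Dimension Thirty\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The ball rigidity theorems of Djitte, Fall, and Weth and of Deng for local minimizing domains of the best fractional Sobolev constant assume that the boundary is smooth. Smoothness in such problems is governed by the fractional Bernoulli, or thin one-phase, problem, whose free boundary condition is $u/\delta^s=C_0$. Its minimizers are smooth outside a set of codimension three, and a basic question is whether singularities occur at all. We prove that they do, for every $0<s<1$ and in every dimension $N\ge30$: in $\R^{2k}$ with $k\ge15$, a cone $\{|x|>\beta|z|\}$ is the positivity set of a global minimizer. The same proof shows that the Simons cone in $\R^{2k}$, $k\ge15$, minimizes the fractional perimeter of every order. The homogeneous solution is not known explicitly. We calibrate it using only its homogeneity, its monotonicity in $|x|$ and $|z|$, and a one-sided bound for its second radial derivative near the axes. The constants in these three facts are independent of $s$, and no numerical computation is used.
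\end{abstract}

\noindent\textbf{Keywords:} fractional Laplacian; shape optimization; overdetermined problem; thin one-phase problem; singular cone; calibration; nonlocal minimal surface

\section{Introduction}

Fix $0<s<1$ and put
\begin{equation}
a=1-2s,\qquad d_s=2^{2s-1}\frac{\Gamma(s)}{\Gamma(1-s)}.
\end{equation}
Points of $\R^{N+1}_+$ are written $X=(\bx,y)$ with $\bx\in\R^N$ and $y>0$. The \emph{extension} of a function $u$ on $\R^N$ is $U(\cdot,y)=P_y*u$, where $P_y$ is the probability density proportional to $y^{2s}(|\bx|^2+y^2)^{-(N+2s)/2}$. By Caffarelli and Silvestre~\cite{CS},
\[
[u]_s^2:=\|(-\Delta)^{s/2}u\|_{L^2}^2=d_s\int_{\R^{N+1}_+}y^a|\nabla U|^2\,dX .
\]
The best fractional Sobolev constant $\lambda_{s,p}(\Omega)$ is the infimum of $[u]_s^2$ over functions that vanish outside $\Omega$ and have unit $L^p$ norm.

Djitte, Fall, and Weth~\cite{DFW} computed the shape derivative of $\lambda_{s,p}$. On the boundary of a smooth local minimizing domain of given volume, their formula yields
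\begin{equation}\label{eq:over}
\frac{u}{\delta^s}=C_0,
\end{equation}
where $\delta$ is the distance to the boundary. With the moving plane method of Fall and Jarohs~\cite{FJ}, they showed that such a domain of class $C^3$ is a ball if $p=1$ or $p\ge2$. Deng~\cite{Deng} treated the remaining range $1<p<2$. For $p=2$, sharp stability of the ball has also been proved~\cite{GNR}.

In \cite{DFW,Deng} the smoothness of the boundary is a hypothesis. It is natural to ask whether minimality under local perturbations already forces it. This matters most for problems with a box constraint or with several eigenvalues, where symmetrization does not identify the optimal domain; see Tortone~\cite{Tortone}. The local model for all these problems is the functional
\begin{equation}\label{eq:J}
\cJ_R(W)=d_s\int_{B_R^+}y^a|\nabla W|^2\,dX+\bigl|\{w>0\}\cap B_R\bigr|
\end{equation}
of Caffarelli, Roquejoffre, and Sire~\cite{CRSire}. Here $B_R^+\subset\R^{N+1}_+$ is a half-ball, $B_R\subset\R^N$ is its flat face, and $w$ is the trace of $W$ on $\{y=0\}$. A function $U$ is a \emph{global minimizer} if $\cJ_R(U)\le\cJ_R(W)$ for every $R$ and every $W\in H^1(B_R^+;y^a)$ that equals $U$ on the spherical part of $\partial B_R^+$. The free boundary condition for \eqref{eq:J} is \eqref{eq:over} with $C_0=1/\Gamma(1+s)$.

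Let $N^*(s)$ be the least dimension in which a homogeneous global minimizer has a singular free boundary. De Silva and Savin~\cite{DS} for $s=1/2$, and Engelstein, Kauranen, Prats, Sakellaris, and Sire~\cite{EKPSS} for all $s$, proved that $N^*(s)\ge3$ and that free boundaries of minimizers are smooth outside a set of codimension three. Fern\'andez-Real and Ros-Oton~\cite{FRcones} excluded nonflat stable axially symmetric cones for $N\le5$. For the Laplacian the critical dimension is at least five~\cite{JS}, and at most seven by the example of De Silva and Jerison~\cite{DJ}. That example rests on an ordinary differential equation for the homogeneous solution, which is not available when $s<1$. To our knowledge, it was not known for any $s\in(0,1)$ whether $N^*(s)$ is finite.

For $N=2k$ we write $\bx=(x,z)\in\R^k\times\R^k$ and
\[
\cC_\beta=\{(x,z):|x|>\beta|z|\}.
\]

\begin{theorem}[Main theorem]\label{thm:main}
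Let $0<s<1$ and $N=2k\ge30$. There exist $\beta\in(2^{-1/2},1]$ and a function $u$, homogeneous of degree $s$ and depending only on $|x|$ and $|z|$, such that
\begin{equation}\label{eq:cone}
\begin{cases}
(-\Delta)^su=0,\quad u>0&\text{in }\cC_\beta,\\
u=0&\text{in }\R^N\setminus\cC_\beta,\\
\dfrac{u}{\delta^s}=\dfrac1{\Gamma(1+s)}&\text{on }\partial\cC_\beta\setminus\{0\}.
\end{cases}
\end{equation}
The extension $U$ of $u$ is a global minimizer of \eqref{eq:J}, and in each half-ball it is the only minimizer with its boundary values.

Consequently $N^*(s)\le30$ for every $s\in(0,1)$. In every dimension $N\ge30$ there is a global minimizer whose free boundary has a singular set of dimension $N-30$.
\end{theorem}

The argument also applies to the nonlocal minimal surfaces of Caffarelli, Roquejoffre, and Savin~\cite{CRSavin}. For $0<s<1/2$, the perimeter of order $2s$ of a set $E$ in a ball $B$ is
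\[
\operatorname{Per}_{2s}(E;B)=\frac12\iint_{\R^{2N}\setminus(B^c)^2}
\frac{|\mathbf 1_E(\bx)-\mathbf 1_E(\bx')|}{|\bx-\bx'|^{N+2s}}\,d\bx\,d\bx'.
\]
The Simons cone $\cC_1$ minimizes the classical perimeter when $N\ge8$~\cite{BDG}. In the nonlocal setting, D\'avila, del Pino, and Wei~\cite{DdPW} studied the stability of Lawson cones for small orders. Felipe-Navarro and Sanz-Perela~\cite{FNSP} proved that the Simons cone is stable when $N\ge14$. We obtain minimality.

\begin{theorem}[Minimality of the Simons cone]\label{thm:simons}
Let $0<s<1/2$ and $N=2k\ge30$. Then
\[
\operatorname{Per}_{2s}(\cC_1;B)\le\operatorname{Per}_{2s}(E;B)
\]
for every ball $B$ and every measurable set $E$ that coincides with $\cC_1$ outside $B$.
\end{theorem}

We do not expect the number $30$ to be optimal, and the values of $N^*(s)$ remain undetermined. Theorem~\ref{thm:main} concerns the local model \eqref{eq:J}. It shows that in high dimensions no blow-up argument can remove the singular set, but it does not construct a singular optimal domain for $\lambda_{s,p}$ itself.

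Two ingredients enter the proofs. The first is an estimate near the axis $\{x=0\}$. With $r=|x|$ and $\omega=3r^2/|X|^2$, we show that
\begin{equation}\label{eq:introaxis}
\frac{rU_{rr}}{U_r}\ge1-(k-5)\frac{\omega}{1-\omega}\qquad\text{when }0<\omega<1.
\end{equation}
The same bound holds with $|z|$ in place of $|x|$.

The second is a calibration. Writing $\zeta=(z,y)$, we represent a competitor above $U$ as $W(X)=U(\psi(X),\zeta)$ with $\psi\ge r$. The translates $U(r+c,\zeta)$ satisfy the free boundary condition but are subsolutions, so they cannot serve as barriers from above. We correct their slopes by an explicit vector field. The derivatives of $U_r$ then occur in only two ways: along rays from the origin, where homogeneity gives them exactly, and in the variable $r$ near the axis, where \eqref{eq:introaxis} applies. Competitors below $U$ are handled by exchanging $x$ and $z$.

The calibration formalism is that of Alberti, Bouchitt\'e, and Dal Maso~\cite{ABD}. Combining a radial derivative with a Hardy inequality is a known device in stability problems; it appears in \cite{CC}, and in \cite{FRcones} for the present functional. Our vector field can be regarded as a nonlinear form of that device. Cones with the same symmetry for the classical one-phase problem were studied by Hong~\cite{Hong}.

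Section~2 constructs the cone and collects estimates for the two extensions. Section~3 proves \eqref{eq:introaxis}, and Section~4 builds the calibration. Section~5 computes its flux through $\{y=0\}$, and Section~6 completes the proofs of both theorems.

\section{The Two Cones and Their Extensions}

From now on $N=2k$ and
\[
m=k-1\ge14,\qquad r=|x|,\qquad\rho=|z|,\qquad
\cL=y^{-a}\dv(y^a\nabla\,\cdot\,)=\Delta+\frac ay\,\partial_y .
\]
The gradient in $\bx$ is denoted by $\nabla'$. Constants $C$ may depend on $N$, $s$, and on radii that have been fixed. We use three known facts.

\begin{itemize}
\item[(F1)] If $u\in H^s_{\rm loc}$ and $\int|u|(1+|\bx|)^{-N-2s}<\infty$, then its extension has finite weighted energy on half-balls, $\cL U=0$, and $-d_s\,y^aU_y\to(-\Delta)^su$ weakly as $y\to0$~\cite{CS}.
\item[(F2)] A weak solution of $\cL U=0$ in $B_1^+$ with zero conormal derivative on the flat face has a $C^\infty$ even reflection. Each derivative is bounded on $B_{3/4}^+$ by $C\sup|U|$~\cite[Theorem~1.1]{STV}.
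\item[(F3)] Let $u\ge0$ be as in (F1) and not identically zero. Suppose that, near a point of a smooth hypersurface, $u$ is $s$-harmonic on one side and zero on the other. Then, near that point, $u$ is of class $C^s$, and $u/\delta^s$ is continuous and positive up to the hypersurface from the first side~\cite[Chapter~2]{FRbook}.
\end{itemize}

\subsection{The choice of the aperture}

Homogeneous $s$-harmonic functions in cones are studied in \cite{BB,TTV}. We need to locate, uniformly in $s$, the cone on which the degree equals $s$.

\begin{proposition}\label{prop:cone}
There exist $\beta\in(2^{-1/2},1]$ and a solution $u\in H^s_{\rm loc}$ of \eqref{eq:cone} that is homogeneous of degree $s$ and depends only on $r$ and $\rho$. It is continuous and satisfies $u\le C\delta^s$.
\end{proposition}

\begin{proof}
Let $S_+$ be the upper unit half-sphere of $\R^{N+1}$. For $0<\vartheta<1$, let $\mu(\vartheta)$ be the minimum of
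\[
\int_{S_+}y^a|\nabla_S\Phi|^2\Big/\int_{S_+}y^a\Phi^2
\]
over functions whose trace vanishes on $\{y=0,\ |x|^2\le\vartheta\}$. The minimizer is positive and unique up to a factor, so it is invariant under $O(k)\times O(k)$. The maps $(x,z,y)\mapsto(cx,z,y)$, followed by radial projection onto $S_+$, carry these zero sets onto one another. They distort the metric and the weight by factors tending to $1$ as $c\to1$. Hence $\mu$ is continuous.

Solutions of $\cL U=0$ of degree $\gamma$ correspond to the eigenvalue $\gamma(\gamma+N-2s)$ on $S_+$. We therefore look for $\vartheta$ with $\mu(\vartheta)=s(N-s)$. Put
\[
Q(\Phi)=d_s\int_{S_+}y^a\bigl(|\nabla_S\Phi|^2-s(N-s)\Phi^2\bigr).
\]
Among functions with zero trace the first eigenfunction is $y^{2s}$, with eigenvalue $2sN>s(N-s)$. So $Q$ is positive definite on those functions.

If $Y$ is a spherical harmonic of degree $j$ on $S^{N-1}$, a classical formula (see~\cite{DKK}) gives
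\[
(-\Delta)^s(|\bx|^sY)=M_j|\bx|^{-s}Y,\qquad
M_j=4^s\,\frac{\Gamma(\frac{j+N+s}2)\Gamma(\frac{j+s}2)}{\Gamma(\frac{j+N-s}2)\Gamma(\frac{j-s}2)} .
\]
The extension of $|\bx|^sY$ is $Q$-orthogonal to all functions with zero trace. By (F1), the minimum of $Q$ among functions with trace $f$ is thus $\sum_jM_j\|f_j\|_2^2$, where $f=\sum_jf_j$ is the expansion in spherical harmonics. We have
\[
M_0<0,\qquad\frac{M_2}{|M_0|}=\frac{N+s}{N-s},\qquad
\frac{M_{j+2}}{M_j}=\frac{(j+N+s)(j+s)}{(j+N-s)(j-s)}\quad(j\ge2).
\]
These ratios exceed $1$ and increase with $s$. Their product telescopes at $s=1$, so that
\begin{equation}\label{eq:Mj}
1\le\frac{M_j}{|M_0|}\le\frac{j(j+N-2)}{N-1}-1\qquad(j=2,4,\dots).
\end{equation}
The upper bound is an equality for $j=0$.

Let $\Phi$ be the minimizer for $\vartheta=1/2$. Its trace $f$ is even and is supported in half of the sphere, so $\|f_0\|_2^2\le\frac12\|f\|_2^2$. The lower bound in \eqref{eq:Mj} gives
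\[
Q(\Phi)\ge|M_0|\bigl(\|f\|_2^2-2\|f_0\|_2^2\bigr)\ge0 .
\]
Hence $\mu(1/2)\ge s(N-s)$.

Next take $f=(|x|^2-\frac13)_+$ and use the normalized measure on $S^{N-1}$. The function $|x|^2-\frac12$ is a spherical harmonic of degree two, with eigenvalue $2N$ and mean square $1/(2N+4)$. Therefore
\[
\int|\nabla f|^2=2N\int f\Bigl(f-\frac16\Bigr),\qquad
\int f\ge\frac16,\qquad\int f^2\le\frac1{36}+\frac1{2N+4}.
\]
It follows that
\[
\int\bigl(|\nabla f|^2-(N-1)f^2\bigr)=(N+1)\int f^2-\frac N3\int f<\frac12-\frac{N-1}{36}<0 .
\]
By the upper bound in \eqref{eq:Mj}, $\sum M_j\|f_j\|_2^2<0$. Hence $\mu(1/3)<s(N-s)$.

Choose $\vartheta\in(1/3,1/2]$ with $\mu(\vartheta)=s(N-s)$, and put $\beta^2=\vartheta/(1-\vartheta)$. Let $U=|X|^s\Phi(X/|X|)$, where $\Phi$ is the positive minimizer, and let $u$ be its trace. The function $U-P_y*u$ is a solution of degree $s$ with zero trace, so it vanishes by the positivity of $Q$. Thus $u$ is $s$-harmonic in $\cC_\beta$ and zero outside. It is positive in $\cC_\beta$ by the strong maximum principle.

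By (F3) and homogeneity, $u$ is continuous and $u\le C\delta^s$. The quotient $u/\delta^s$ is invariant under dilations and under $O(k)\times O(k)$. These maps act transitively on $\partial\cC_\beta\setminus\{0\}$, so the quotient is a positive constant there. Multiplying $u$ by a constant gives \eqref{eq:cone}.
\end{proof}

\subsection{Pointwise estimates and monotonicity}

We treat two cases together.
\begin{itemize}
\item \emph{The Bernoulli case:} $0<s<1$, $\cC=\cC_\beta$, $u$ is given by Proposition~\ref{prop:cone}, and $\gamma=s$.
\item \emph{The Simons case:} $0<s<1/2$, $\cC=\cC_1$, $u=\operatorname{sign}(r-\rho)$, and $\gamma=0$.
\end{itemize}
The extension $U$ of $u$ is homogeneous of degree $\gamma$, and in both cases
\begin{equation}\label{eq:b}
b:=a+2\gamma\in(0,1].
\end{equation}
Let $\delta(\bx)=\operatorname{dist}(\bx,\partial\cC)$ and $\ell=\delta+y$.

\begin{lemma}\label{lem:est}
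In both cases,
\begin{equation}\label{eq:est1}
|\nabla'U|\le C\ell^{\gamma-1},\qquad|y^aU_y|\le C\ell^{\gamma-2s}.
\end{equation}
In the Bernoulli case, with $\eta=\min\{2s,2-2s\}$,
\begin{equation}\label{eq:est2}
|y^aU_y|\,|\nabla'U|\le Cy^\eta\ell^{-1-\eta}.
\end{equation}
In the Simons case,
\begin{equation}\label{eq:est3}
1-|U|\le C(y/\ell)^{2s},\qquad y|U_y|\le C(1-|U|),
\end{equation}
and for $i\le2$ and $|\alpha|\le1$ with $i+|\alpha|\ge1$,
\begin{equation}\label{eq:est4}
|(y\partial_y)^i\partial_{\bx}^\alpha U|\le C(y/\ell)^{2s}\ell^{-|\alpha|}.
\end{equation}
\end{lemma}

\begin{proof}
The Poisson kernel satisfies
\begin{equation}\label{eq:P}
|(y\partial_y)^i\partial_{\bv}^\alpha P_y(\bv)|\le CP_y(\bv)(|\bv|+y)^{-|\alpha|}.
\end{equation}
In the Simons case, subtract the constant $u(\bx)$ from $u$ before differentiating the convolution. The integral then extends only over $|\bv|\ge\delta$. This gives \eqref{eq:est4} and the first bound in \eqref{eq:est3}, and \eqref{eq:est1} follows. The second bound in \eqref{eq:est3} comes from applying \eqref{eq:P} to the nonnegative functions $1\pm u$.

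In the Bernoulli case, $u\le C\delta^s$ gives $U\le C\ell^s$. If $y\ge\delta/2$, interior estimates give $|\nabla U|\le C\ell^{s-1}$. If $y<\delta/2$ and $\bx\notin\cC$, then \eqref{eq:P} gives
\[
|\nabla'U|\le Cy^{2s}\ell^{-1-s},\qquad|y^aU_y|\le C\ell^{-s}.
\]
If $y<\delta/2$ and $\bx\in\cC$, apply (F2) in the half-ball of radius $\delta$ about $(\bx,0)$. Since the reflection is even,
\[
|\nabla'U|\le C\ell^{s-1},\qquad|U_y|\le Cy\,\ell^{s-2}.
\]
Each of these three sets of bounds implies \eqref{eq:est1} and \eqref{eq:est2}.
\end{proof}

By \eqref{eq:est1} and \eqref{eq:b}, $U$ has finite weighted energy on half-balls in both cases.

\begin{lemma}\label{lem:mono}
For $y>0$ one has $U_r>0$ when $r>0$, and $U_\rho<0$ when $\rho>0$.
\end{lemma}

\begin{proof}
Fix $c>0$ and let $X^*$ be the reflection of $X$ across $\{x_1=c\}$. We claim that
\[
v(X):=U(X^*)-U(X)\le0\qquad\text{in }\{x_1>c\}.
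\]
On this set the reflection decreases $r$, so $\bx^*\in\cC$ implies $\bx\in\cC$. In the Simons case the trace of $v$ is therefore odd under the reflection and nonpositive on $\{x_1>c\}$. The claim follows because $P_y$ is radially decreasing.

In the Bernoulli case, suppose that $v>0$ at a point of $\{y=0,\ x_1>c\}$. Then $\bx^*$ and $\bx$ both lie in $\cC$, and by (F2) $v$ is a smooth even solution near that point. Put
\[
\phi(X)=|X|^2+(N+3)x_1(1-x_1),
\]
so that $\cL\phi<0$. For large $R$, we compare $v$ with $CR^s\phi((X-ce_1)/R)$ on
\[
\{|X-ce_1|\le R,\ x_1\ge c,\ y\ge0\}.
\]
The barrier is nonnegative, and it dominates $v$ on the spherical part and on $\{x_1=c\}$. A positive maximum of the difference elsewhere would contradict $\cL\phi<0$. This includes points with $y=0$, where $\cL$ acts on smooth even functions as $\Delta_{\bx}+(1+a)\partial_y^2$. At a fixed point the barrier is $O(R^{s-1})$, and letting $R\to\infty$ proves the claim.

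Since $c$ is arbitrary, $\partial_{x_1}U\ge0$ in $\{x_1>0,\ y>0\}$. This derivative solves $\cL(\partial_{x_1}U)=0$ and is not identically zero, so it is positive. The argument for $\rho$ is the same, with $z_1$ in place of $x_1$ and $-v$ in place of $v$.
\end{proof}

\section{A One-Sided Estimate near the Axis}

In Sections 3--5 we work in any one of three configurations:
\begin{itemize}
\item[(I)] the Bernoulli case;
\item[(II)] the Bernoulli case with the names of $x$ and $z$ exchanged;
\item[(III)] the Simons case.
\end{itemize}
We write $\zeta=(z,y)\in\R^{k+1}$ and $U=U(r,\zeta)$. By Lemma~\ref{lem:mono}, $U_r$ is positive in (I) and (III), and negative in (II). Set
\[
D=\tfrac13|X|^2-r^2,\qquad K=\{X\ne0:\ D\ge0,\ y\ge0\}.
\]
Since $2^{-1/2}<\beta\le1$, the set $K$ does not meet $\partial\cC\times\{0\}$. In (I) and (III), $u$ is constant near $K\cap\{y=0\}$. In (II), that set lies in $\cC$, and $U$ has a smooth even reflection across it.

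\begin{lemma}\label{lem:axis}
Let $\omega=3r^2/|X|^2$. If $y>0$ and $0<\omega<1$, then
\begin{equation}\label{eq:axis}
\frac{rU_{rr}}{U_r}\ge1-(m-4)\frac{\omega}{1-\omega}.
\end{equation}
\end{lemma}

\begin{proof}
Put $V=|U_r|/r$ and $\widetilde V=V_r/r$. Because $U$ is smooth and radial in $x$, these are smooth even functions of $r$. They are homogeneous of degrees $\gamma-2$ and $\gamma-4$, and they are continuous on $K$. In (I) and (III) they vanish on $K\cap\{y=0\}$, by the Poisson formula. In (II) they are smooth and even across this set.

The operators
\[
\cL_i=\partial_r^2+\frac{m+2i}{r}\partial_r+\Delta_\zeta+\frac ay\partial_y
\]
satisfy $r^{-1}\partial_r\cL_i=\cL_{i+1}r^{-1}\partial_r$. Since $\cL_0U=0$, we obtain $\cL_1V=0$, and hence
\[
\cL_2V=2\widetilde V,\qquad\cL_2\widetilde V=0 .
\]
Direct computation and Euler's identity for $V$ give
\[
|\nabla D|^2=\tfrac43D+\tfrac83r^2,\qquad
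\cL_2D=-\tfrac23(m+8-a),\qquad
\nabla D\cdot\nabla V=\tfrac23(\gamma-2)V-2r^2\widetilde V .
\]
Therefore, where $D>0$,
\[
\cL_2\Bigl(\frac VD\Bigr)=\Bigl(\frac2D+\frac{4r^2}{D^2}\Bigr)\widetilde V
+\frac V{D^2}\Bigl(\frac{2m+32-2b}{3}+\frac{16r^2}{3D}\Bigr).
\]
Let $A=m-4$ and $G=\widetilde V+AV/D$. As $m\ge14$, we have $2A\ge(2m+32)/3$ and $4A\ge16/3$. Substituting $\widetilde V=G-AV/D$ yields
\begin{equation}\label{eq:G}
\cL_2G\le A\Bigl(\frac2D+\frac{4r^2}{D^2}\Bigr)G .
\end{equation}

We show that $G\ge0$. First, $\liminf G\ge0$ at every point of $K\cap\{D=0\}$. This is clear if $V>0$ at the point. If $V=0$ there, then $y=0$ and $r>0$. The nonnegative function $V$ then has a minimum in $r$ at that point, so $\widetilde V=0$, and we use $G\ge\widetilde V$.

Suppose that $-c:=\inf|X|^{4-\gamma}G$ is negative. By homogeneity and the preceding paragraph, the infimum is attained at a point with $D>0$. At that point either $y>0$, or we are in (II). The function $G+c|X|^{\gamma-4}$ is smooth there and has a minimum, so $\cL_2$ of it is nonnegative. This remains true if $r=0$ or $y=0$, by evenness and because $1+a>0$. However, $\cL_2G<0$ there by \eqref{eq:G}, and
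\[
\cL_2|X|^{\gamma-4}=(\gamma-4)(2m+1+a+\gamma)|X|^{\gamma-6}<0 .
\]
This contradiction proves $G\ge0$. Finally, $rU_{rr}/U_r=1+r^2\widetilde V/V$ and $r^2/D=\omega/(1-\omega)$, which gives \eqref{eq:axis}.
\end{proof}

\section{The Calibration}

\subsection{Three explicit functions}

For $0<r\le\tau$ and $y>0$, define
\begin{equation}\label{eq:defs}
t=\frac r\tau,\qquad
\omega=\frac{3\tau^2}{\tau^2+|\zeta|^2},\qquad
g=U_r(\tau,\zeta).
\end{equation}
The calibration is built from the $C^1$ functions
\begin{equation}\label{eq:Schi}
S=\frac{1-t^2}{3-2t^2},\qquad
\chi=(1-\omega)_+^2,\qquad
h=\frac{S(1-\chi)}{\tau}.
\end{equation}
Derivatives in $\tau$ and $\zeta$ are taken at fixed $r$.

\begin{lemma}\label{lem:alg}
The following inequalities hold:
\begin{gather}
1-t^4-h^2|\zeta|^2\ge2S,\label{eq:alg1}\\
\frac{m(1-t)-2t}{\tau}\,g^2+\partial_\tau(Sg^2)+y^{-a}\dv_\zeta(y^ahg^2\zeta)
\ge\frac{8(1-t)^2}{\tau}\,g^2.\label{eq:alg2}
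\end{gather}
\end{lemma}

\begin{proof}
We have
\[
h^2|\zeta|^2=S^2(1-\chi)^2\,\frac{3-\omega}{\omega}.
\]
The factor multiplying $S^2$ is at most $2$ when $\omega\ge1$. When $\omega=1-v<1$, it equals
\[
2+3v-v^2-3v^3-v^4 .
\]
This is at most $3$, because $v^2\ge v-\frac14$ and $3v^3\ge\frac94v-\frac34$ for $v\ge0$. Thus $h^2|\zeta|^2\le3S^2$. With $q=3-2t^2\in[1,3]$ we have $S=(q-1)/(2q)$, and
\[
1-t^4-2S-3S^2=S^2(q-1)(3-q)\ge0 .
\]
This proves \eqref{eq:alg1}.

For \eqref{eq:alg2}, split $S=h\tau+S\chi$. The function $g^2$ is homogeneous of degree $2\gamma-2$ in $(\tau,\zeta)\in\R^{k+2}$, and $\chi$ is homogeneous of degree zero. Hence
\begin{align*}
\partial_\tau(h\tau g^2)+y^{-a}\dv_\zeta(y^ahg^2\zeta)
&=(k+2+a)hg^2+(\tau\partial_\tau+\zeta\cdot\nabla_\zeta)(hg^2)\\
&=\frac{g^2}{\tau}(1-\chi)\bigl[(m+b)S-tS'(t)\bigr].
\end{align*}
For the other part,
\[
\partial_\tau(S\chi g^2)=\frac{g^2}{\tau}\Bigl[-tS'(t)\chi+S\Bigl(\tau\partial_\tau\chi+2\chi\frac{\tau g_\tau}{g}\Bigr)\Bigr].
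\]
The left side of \eqref{eq:alg2} is therefore $g^2/\tau$ times
\begin{equation}\label{eq:B}
m(1-t)-2t-tS'(t)+SB,\qquad
B=(m+b)(1-\chi)+\tau\partial_\tau\chi+2\chi\frac{\tau g_\tau}{g}.
\end{equation}

If $\omega\ge1$, then $B=m+b\ge2$. If $\omega<1$, then
\[
\tau\partial_\tau\chi=-4\omega(1-\omega)(1-\omega/3),
\]
and Lemma~\ref{lem:axis}, applied at $(\tau,\zeta)$, gives
\begin{align*}
B&\ge m\omega(2-\omega)-4\omega(1-\omega)+2(1-\omega)^2-2(m-4)\omega(1-\omega)\\
&=2+(m-2)\omega^2 .
\end{align*}
So $B\ge2$ everywhere. Since $-tS'(t)=(3-q)/q^2$ and $2S=1-1/q$, the first expression in \eqref{eq:B} is at least
\[
(m+2)(1-t)-\frac{(q-1)(q+3)}{q^2}\ge(m+2)(1-t)-8(1-t^2)\ge8(1-t)^2 .
\]
The last step uses $m\ge14$.
\end{proof}

\subsection{The energy inequality}

For $T>0$ put $U^T(X)=U(r+T,\zeta)$. We call $W$ \emph{admissible} if the following hold for some $R,T>0$: the function $W$ has finite weighted energy on half-balls, it equals $U$ outside $B_R^+$, and it lies between $U$ and $U^T$. No symmetry of $W$ is assumed.

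By strict monotonicity, there is a unique function $\psi$ with
\begin{equation}\label{eq:psi}
W(X)=U(\psi(X),\zeta),\qquad r\le\psi(X)\le r+T .
\end{equation}
It belongs to $H^1_{\rm loc}(\{r>0,\ y>0\})$, because the inverse of $\tau\mapsto U(\tau,\zeta)$ is smooth for $\tau,y>0$. Define
\begin{equation}\label{eq:F}
Z(X,\tau)=\Bigl(t^2g\,\frac xr,\ \nabla_\zeta U(\tau,\zeta)-hg\,\zeta\Bigr),\qquad
F(X)=2y^a\int_r^{\psi(X)}g\,Z(X,\tau)\,d\tau .
\end{equation}
Let $F_y$ be the last component of $F$, and put
\begin{equation}\label{eq:rem}
\mathcal R(W)=16\int_{B_R^+}y^a\int_r^{\psi(X)}(1-t)^2g^2\,\frac{d\tau}{\tau}\,dX\ge0 .
\end{equation}

\begin{proposition}\label{prop:calib}
Let $W$ be admissible, and suppose that the limit
\[
\Theta=\lim_{y\to0}\int_{B_R}F_y(\bx,y)\,d\bx
\]
exists. Then
\begin{equation}\label{eq:energy}
\int_{B_R^+}y^a\bigl(|\nabla W|^2-|\nabla U|^2\bigr)\,dX\ge\mathcal R(W)-\Theta .
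\end{equation}
\end{proposition}

\begin{proof}
We compute in $\{r>0,\ y>0\}$. Outside the integrals, $g$, $Z$, $t$, $h$, $S$, and $\nabla_\zeta U$ are evaluated at $\tau=\psi(X)$ unless another argument is shown. The equation $\cL_0U=0$ gives
\[
y^{-a}\dv_\zeta(y^ag\nabla_\zeta U)=\frac12\partial_\tau\bigl(|\nabla_\zeta U|^2-g^2\bigr)-\frac m\tau g^2 .
\]
We also have
\[
\dv_x\Bigl(t^2\frac xr\Bigr)=\frac{(m+2)t}{\tau}.
\]
The lower limit of integration in \eqref{eq:F} contributes $-2U_r(X)^2$ to $y^{-a}\dv F$. The chain rule therefore yields
\begin{align*}
y^{-a}\dv F={}&2gZ\cdot\nabla\psi+|\nabla_\zeta U|^2-g^2-|\nabla U(X)|^2\\
&-2\int_r^\psi\Bigl[\frac{m(1-t)-2t}{\tau}g^2+y^{-a}\dv_\zeta(y^ahg^2\zeta)\Bigr]d\tau .
\end{align*}
On the other hand, $\nabla W=g\nabla\psi+(0,\nabla_\zeta U)$, and so
\[
|\nabla W|^2\ge2Z\cdot\nabla W-|Z|^2
=2gZ\cdot\nabla\psi+|\nabla_\zeta U|^2-(t^4+h^2|\zeta|^2)g^2 .
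\]
Subtract the two formulas. By \eqref{eq:alg1}, and since $S=0$ at $\tau=r$,
\[
(1-t^4-h^2|\zeta|^2)g^2\ge2Sg^2=2\int_r^\psi\partial_\tau(Sg^2)\,d\tau .
\]
Then \eqref{eq:alg2} gives
\begin{equation}\label{eq:pointwise}
y^a\bigl(|\nabla W|^2-|\nabla U|^2\bigr)\ge\dv F+16y^a\int_r^\psi(1-t)^2g^2\,\frac{d\tau}\tau .
\end{equation}

The field $F$ vanishes outside $B_R^+$. It is bounded on $\{y\ge\varepsilon\}$ for every $\varepsilon>0$, because $h|\zeta|\le1$. Multiply \eqref{eq:pointwise} by a cutoff that removes $\{r<\varepsilon'\}$, and by a nondecreasing function $\phi(y)$ that passes from $0$ to $1$ on $[\varepsilon,2\varepsilon]$. Integrate by parts. The gradient of the first cutoff contributes $O((\varepsilon')^{k-1})$, which vanishes as $\varepsilon'\to0$. The remaining term is $-\int\phi'F_y$, and it tends to $-\Theta$ as $\varepsilon\to0$.
\end{proof}

\section{The Flux through the Thin Space}

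Let $W$ be admissible, with trace $w$. We take the representative that is absolutely continuous on almost every vertical line. Since $1-a=2s$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:trace}
y^{-2s}|W(\bx,y)-w(\bx)|^2\le\frac1{2s}\int_0^y\sigma^aW_y(\bx,\sigma)^2\,d\sigma .
\end{equation}
The right side tends to zero as $y\to0$, both almost everywhere and in $L^1(B_R)$. The same is true with $U$ and $u$ in place of $W$ and $w$.

Put $j(\tau,z,y)=2y^aU_yU_r(\tau,z,y)$. Then
\[
F_y=\int_r^\psi j\,d\tau-2y^{1+a}\int_r^\psi hg^2\,d\tau .
\]
For fixed $z$, let $\tau_*$ be the radius at which the ray $\{(\tau x/r,z):\tau>0\}$ meets $\partial\cC$. Along this ray, $\ell$ is comparable to $|\tau-\tau_*|+y$. By \eqref{eq:est1},
\[
y^{1+a}hg^2\le\frac Cr\,y^{1+a}\ell^{2\gamma-2}\le\frac Cr\,|\tau-\tau_*|^{b-1}.
\]
The middle expression tends to zero with $y$ when $\tau\ne\tau_*$. The last one is integrable over $\bx\in B_R$ and $0<\tau<R+T$. By dominated convergence,
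\begin{equation}\label{eq:Theta}
\Theta=\lim_{y\to0}\int_{B_R}\int_r^{\psi(\bx,y)}j\,d\tau\,d\bx ,
\end{equation}
provided that the limit on the right exists.

\subsection{The Bernoulli case}

\begin{proposition}\label{prop:fluxB}
In configurations {\rm(I)} and {\rm(II)},
\[
d_s\Theta=\bigl|\{w>0\}\cap B_R\bigr|-\bigl|\{u>0\}\cap B_R\bigr| .
\]
\end{proposition}

\begin{proof}
The extension of the one-dimensional function $\xi_+^s$ is
\[
\cU(\xi,y)=2^{-s}\bigl(\xi+\sqrt{\xi^2+y^2}\bigr)^s .
\]
The substitution $\xi=\sinh\sigma$ gives
\begin{equation}\label{eq:mass}
\int_\R2\,\cU_y\,\cU_\xi(\xi,1)\,d\xi
=\frac{2s^2}{4^s}\int_\R\frac{e^{(2s-1)\sigma}}{\cosh\sigma}\,d\sigma
=\frac{2\pi s^2}{4^s\sin\pi s}=\frac{\Gamma(1+s)^2}{d_s}.
\end{equation}

Fix $\bx\notin\partial\cC$ with $x\ne0$ and $z\ne0$, at which the right side of \eqref{eq:trace} tends to zero. Let $\bx_*=(\tau_*x/r,z)$, let $\nu$ be the inner unit normal to $\cC$ at $\bx_*$, and put $c=\nu\cdot(x/r,0)\ne0$. By \eqref{eq:cone}, with $C_0=1/\Gamma(1+s)$,
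\[
\varepsilon^{-s}u(\bx_*+\varepsilon\bv)\longrightarrow C_0(\bv\cdot\nu)_+^s,
\]
and the left side is bounded by $C|\bv|^s$. The Poisson formula shows that $\varepsilon^{-s}U(\bx_*+\varepsilon\bv,\varepsilon y)$ converges to $C_0\,\cU(\bv\cdot\nu,y)$, together with its derivatives, for $y>0$.

On the ray at height $y$, use the variable $\xi=c(\tau-\tau_*)/y$, and write $j\,d\tau=j_y(\xi)\,d\xi$. Then $U$ is increasing in $\xi$. For fixed $\xi$, as $y\to0$,
\[
y^{-s}U\to C_0\,\cU(\xi,1),\qquad j_y(\xi)\to2C_0^2\,\cU_y\,\cU_\xi(\xi,1).
\]
By \eqref{eq:est2}, $|j_y(\xi)|\le C(1+|\xi|)^{-1-\eta}$, uniformly in $\bx$ and $y$.

It remains to follow the endpoints. The value of $\xi$ at $\tau=r$ tends to $+\infty$ if $u(\bx)>0$, and to $-\infty$ otherwise. By \eqref{eq:trace}, $y^{-s}W(\bx,y)$ tends to $+\infty$ if $w(\bx)>0$, and to $0$ if $w(\bx)=0$. Since $\cU(\xi,1)$ is positive and finite for every $\xi$, the value of $\xi$ at $\tau=\psi$ tends to $+\infty$ or to $-\infty$, respectively. Hence \eqref{eq:mass} gives
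\[
d_s\int_r^{\psi}j\,d\tau\longrightarrow\mathbf 1_{\{w>0\}}(\bx)-\mathbf 1_{\{u>0\}}(\bx).
\]
These integrals are uniformly bounded, and the assertion follows from \eqref{eq:Theta}.
\end{proof}

\subsection{The Simons case}

\begin{proposition}\label{prop:fluxS}
In configuration {\rm(III)}, if $w$ takes only the values $\pm1$, then $\Theta=0$.
\end{proposition}

\begin{proof}
Along a ray, $j\,d\tau=2y^{-2s}(yU_y)\,dU$, and $U$ is increasing. The second bound in \eqref{eq:est3} therefore gives, for every $\tau_1\ge0$,
\begin{equation}\label{eq:tails}
\begin{aligned}
\int_0^{\tau_1}|j|\,d\tau&\le Cy^{-2s}\bigl(1+U(\tau_1,\zeta)\bigr)^2,\\
\int_{\tau_1}^\infty|j|\,d\tau&\le Cy^{-2s}\bigl(1-U(\tau_1,\zeta)\bigr)^2 .
\end{aligned}
\end{equation}
Let $I(\rho,y)=\int_0^\infty j\,d\tau$. At each endpoint, use the first or the second line of \eqref{eq:tails} according as the corresponding trace equals $-1$ or $1$. This gives
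\[
\Bigl|\int_r^\psi j\,d\tau\Bigr|\le|I(\rho,y)|+Cy^{-2s}\bigl(|W-w|^2+|U-u|^2\bigr).
\]
The last term tends to zero in $L^1(B_R)$ by \eqref{eq:trace}. Homogeneity gives $I(\rho,y)=\rho^{-2s}I(1,y/\rho)$, and \eqref{eq:tails} gives $|I(1,y)|\le Cy^{-2s}$. By dominated convergence, it suffices to prove that $I(1,y)\to0$ as $y\to0$.

Regard $U$ as a function of $(r,\rho,y)$ and set
\[
f(\xi,v)=U(e^{\xi/2},e^{-\xi/2},e^v).
\]
This function is odd in $\xi$, because exchanging $x$ and $z$ changes the sign of $U$. With $v=\log y$ we have $U(e^\xi,1,y)=f(\xi,v-\xi/2)$. By \eqref{eq:tails} and \eqref{eq:est3}, the range $|\log\tau|>1$ contributes $O(y^{2s})$ to $I(1,y)$. Thus
\[
I(1,y)=2y^{-2s}\int_{-1}^1\Bigl(f_vf_\xi-\tfrac12f_v^2\Bigr)(\xi,v-\xi/2)\,d\xi+O(y^{2s}).
\]
For $|\xi|\le1$ and second argument within $1/2$ of $v$, \eqref{eq:est4} gives
\[
|f_v|+|f_{vv}|+(|\xi|+y)\bigl(|f_\xi|+|f_{\xi v}|\bigr)\le C\Bigl(\frac y{|\xi|+y}\Bigr)^{2s}.
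\]
The function $(f_vf_\xi)(\,\cdot\,,v)$ is odd, so its integral over $[-1,1]$ vanishes. Subtracting it and applying the mean value theorem in $v$, we obtain
\[
|I(1,y)|\le C\int_0^1\frac{y^{2s}}{(\xi+y)^{4s}}\,d\xi+Cy^{2s}.
\]
The integrand tends to zero with $y$. It is bounded by $\xi^{-2s}$, which is integrable because $s<1/2$. Hence $I(1,y)\to0$.
\end{proof}

\section{Minimality of the Cones}

We first record that for fixed $R$, in each configuration,
\begin{equation}\label{eq:UT}
\int_{B_R^+}y^a|\nabla U^T|^2\,dX\le C\bigl(T^{2\gamma-2}+T^{2\gamma-4s}\bigr)\longrightarrow0
\qquad\text{as }T\to\infty .
\end{equation}
Indeed, $\ell$ is comparable to $T$ at the translated points. So \eqref{eq:UT} follows from \eqref{eq:est1} and the local integrability of $y^{\pm a}$. For large $T$, the trace of $U^T$ on $B_R$ is positive in (I), equal to zero in (II), and equal to $1$ in (III).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
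Let $u$ be given by Proposition~\ref{prop:cone}. Let $W\ne U$ be a competitor in $B_R^+$, extended by $U$ outside. We must prove that $\cJ_R(W)>\cJ_R(U)$. Since
\begin{equation}\label{eq:lattice}
\cJ_R(\max\{W,U\})+\cJ_R(\min\{W,U\})=\cJ_R(W)+\cJ_R(U),
\end{equation}
we may assume that $W\ge U$ or that $W\le U$.

If $W\ge U$, use configuration (I) and put $W_T=\min\{W,U^T\}$. If $W\le U$, use configuration (II) and put $W_T=\max\{W,U^T\}$. In either case $W_T$ is admissible for large $T$, and its trace has the same positivity set in $B_R$ as $w$. By \eqref{eq:UT},
\[
\cJ_R(W_T)\le\cJ_R(W)+o(1)\qquad\text{as }T\to\infty .
\]
Propositions~\ref{prop:calib} and~\ref{prop:fluxB} give
\[
\cJ_R(W_T)\ge\cJ_R(U)+d_s\mathcal R(W_T).
\]
The function $\psi$ associated with $W_T$ is nondecreasing in $T$, and it exceeds $r$ wherever $W\ne U$. By \eqref{eq:rem}, $\mathcal R(W_T)$ is therefore positive and nondecreasing in $T$. Letting $T\to\infty$ proves that $\cJ_R(W)>\cJ_R(U)$.

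The free boundary $\partial\cC_\beta$ is not a $C^1$ hypersurface at the origin, so $N^*(s)\le30$. For $N>30$, take the minimizer in dimension $30$ and regard it as independent of the last $N-30$ horizontal variables. For almost every value of those variables, the slice of a competitor is a competitor in dimension $30$. Apply the inequality just proved to each slice, discard the derivatives in the added variables, and integrate. This shows that the resulting function is a global minimizer. The singular set of its free boundary is $\{0\}\times\R^{N-30}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simons}]
Let $U$ be the extension of $\operatorname{sign}(r-\rho)$. By \cite[Proposition~7.3]{CRSavin}, the set $\cC_1$ minimizes $\operatorname{Per}_{2s}$ in every ball provided that
\begin{equation}\label{eq:crs}
\int_{B_R^+}y^a|\nabla W|^2\,dX\ge\int_{B_R^+}y^a|\nabla U|^2\,dX
\end{equation}
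for every $R$ and every $W$ of finite energy that equals $U$ outside $B_R^+$ and has trace with values in $\{-1,1\}$.

The identity \eqref{eq:lattice} holds for the weighted Dirichlet integral alone, so we may again assume that $W\ge U$ or $W\le U$. The transformation $W(x,z,y)\mapsto-W(z,x,y)$ fixes $U$ and exchanges these two classes. It is therefore enough to consider $W\ge U$.

For large $T$, the function $W_T=\min\{W,U^T\}$ is admissible in configuration (III) and has the same trace as $W$. Propositions~\ref{prop:calib} and~\ref{prop:fluxS} give \eqref{eq:crs} for $W_T$. By \eqref{eq:UT}, letting $T\to\infty$ gives it for $W$.
\end{proof}

\end{document}
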